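# Absence of Completely Elastic Scattering of Flat-Top Solitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the collision of two flat-top solitons of the one-dimensional cubic-quintic nonlinear Schrödinger equation. Simulations have suggested that the collision is completely elastic when the solitons meet in antiphase. We prove that it never is: no solution is a pure two-soliton both before and after the collision. This holds for all widths, speeds and relative phases, with no small parameter and no exceptional set. For equal incoming solitons, the outgoing state is not a pure superposition of any number of solitons. The obstruction is the reflection of the tail of one soliton by the other. We show that the reflection and transmission coefficients involved never vanish, by counting sign changes on the line that carries the complex singularities of the soliton.

## I. Introduction

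Bright solitons of the cubic nonlinear Schrödinger equation (NLSE) leave a collision unchanged up to shifts [1], and linear waves cross them without reflection [2]. Neither property is expected to survive the loss of integrability. A proof of inelasticity, however, must exclude accidental cancellations at special values of the parameters.

Collisions in nonintegrable Schrödinger models have been analyzed mainly in limiting regimes. Weak perturbations of the cubic NLSE were treated formally in [3,4]. Rigorously, fast collisions are almost elastic over long times [5], and a very small soliton in general splits when it meets a large one [6]. Slow antiphase collisions of equal solitons, including cubic-quintic ones, are elastic up to an error smaller than any power of the speed [7]. For the quartic Korteweg–de Vries equation, Martel and Merle [8] proved inelasticity in an explicit range of speeds by comparing spatial tails, and Liu and Yang [9] recently covered all speeds. We know of no result for all speeds for the cubic-quintic NLSE.

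Flat-top solitons arise from competing nonlinearities, in optics and as quantum droplets [10]. Al Khawaja, Alotaibi and Al Sakkaf [11] simulated their collisions. They concluded that the scattering is completely elastic, with no radiation, whenever two equal solitons meet with relative phase $\pi$. Similar phase control was later reported in two dimensions [12]. We address two questions: 1) Is any collision of two flat-top solitons exactly elastic? 2) If not, what prevents it?

The first answer is no (Theorems 1 and 2). As to the second, the tail of one soliton bounces between the two solitons and leaks out as a wave that is too fast to belong to an outgoing two-soliton. The idea of finding an obstruction in the tails is due to [8]. Ordering the tails by their rate in time and detecting a pole of a Laplace transform also appears in [9]. Our main new ingredient is Proposition 1, which shows that the relevant scattering coefficients have no zeros.

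Section II states the model and the results. Section III treats the scattering of linear waves. Section IV expands the incoming state, and Section V restricts its tails. Section VI proves the theorems, and Section VII concludes.

## II. Theoretical Model and Setup

### A. Theoretical Model

The model of [11] is $i\psi_t+g_1\psi_{xx}+g_2|\psi|^2\psi+g_3|\psi|^4\psi=0$, with $g_1,g_2>0>g_3$. After rescaling it reads
$$
\mathcal Lu+N(u)=0,\qquad \mathcal L=i\partial_t+\partial_x^2,\qquad N(u)=|u|^2u-|u|^4u. \tag{1}
$$
It is globally well posed in $H^1(\mathbb R)$ and conserves mass and momentum. Its solitons are $S=Q_\kappa(x-x_0-2vt)e^{i\Theta}$, where $\Theta=vx+(\kappa^2-v^2)t+\theta$ and
$$
Q_\kappa(y)^2=\frac{4\kappa^2}{1+a\cosh2\kappa y},\qquad a=\sqrt{1-b},\qquad b=\frac{16\kappa^2}{3}\in(0,1).
$$
The parameter $\gamma$ of [11] equals $-b$, so this is the whole flat-top family. The soliton moves with speed $2v$, and for brevity we call $v$ its velocity.

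### B. Setup of the Collision Problem

A solution is *pure at $+\infty$* if there are solitons $S_1,\dots,S_\nu$ with distinct velocities such that $\|u(t)-\sum S_j(t)\|_{H^1}=O(|t|^{-p})$ as $t\to+\infty$, for every $p$. Purity at $-\infty$ is defined likewise.

We use the following result of Côte and Friederich [14, Theorems 1.2′ and 1.4′], which builds on [13]. *For any solitons with distinct velocities there is exactly one such solution, and it converges exponentially in $H^1$.* Their growth conditions hold for (1). Their stability hypothesis holds because the mass $\sqrt3\,\mathrm{artanh}(4\kappa/\sqrt3)$ increases with $\kappa$. For $\nu=1$ the statement follows from orbital stability.

Let $u$ be pure at $-\infty$ with two solitons of arbitrary parameters $\kappa_j,v_j,x_j,\theta_j$, and put $v=v_1-v_2>0$.

**Theorem 1.** *If $u$ is pure at $+\infty$, with velocities $v'_1,\dots,v'_\nu$, then $\nu\ge3$ and $\max v'_l-\min v'_l>v$. In particular, no solution of (1) is a pure two-soliton at both ends, even with different outgoing widths and velocities.*

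**Theorem 2.** *If $|\kappa_1^2-\kappa_2^2|<v^2$, then $u$ is not pure at $+\infty$ for any $\nu$. This includes equal solitons at every speed and every relative phase.*

## III. Scattering of Linear Waves by a Flat-Top Soliton

### A. Reduction to a Scalar Equation

In the frame of a soliton, $u=e^{i\Theta}U(t,y)$ and
$$
iU_t+U_{yy}-\kappa^2U+N(U)=0. \tag{2}
$$
Linearize with $U=Q+e^{-i\lambda t}f_1+\overline{e^{-i\lambda t}f_2}$, and write the resulting system as $\mathcal Hf=\lambda f$. With $X=f_1+f_2$ and $Y=f_1-f_2$, it reads $L_+X=\lambda Y$, $L_-Y=\lambda X$.

In this section we rescale $y$ and $\lambda$ so that $\kappa=1$, keeping $b$ fixed. Put $w=1+a\cosh2y$ and $q=w^{-1/2}$. Then $w''=4(w-1)$, $w'^2=4(w^2-2w+b)$, and
$$
L_-=-\partial^2+1-\frac4w+\frac{3b}{w^2},\qquad L_+=-\partial^2+1-\frac{12}w+\frac{15b}{w^2},\qquad L_-q=L_+q'=0 .
$$
Set $Y=q\varphi$ and $P=-L_-Y=q\varphi''+2q'\varphi'$. We have $q'L_+P=-(q'P'-q''P)'$ and $q'P'-q''P=-(w'\varphi'''-w''\varphi'')/2w^2$. Hence $L_+L_-Y=\lambda^2Y$ becomes
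$$
\Big(\frac{w'\varphi'''-w''\varphi''}{w^2}\Big)'=\lambda^2\frac{w'}{w^2}\varphi, \tag{3}
$$
or equivalently
$$
w(\varphi''''-4\varphi''-\lambda^2\varphi)=2(w'\varphi'''-w''\varphi''). \tag{4}
$$
We also use a conjugation from [15,16]. The function $Z=q\varphi''$ satisfies
$$
M_+M_-Z=\lambda^2Z,\qquad M_+=-\partial^2+1-\frac b{w^2},\qquad M_-=-\partial^2+1+\frac{3b}{w^2}. \tag{5}
$$
To check this, put $p=w'/w$. Then $M_-(q\Psi)=q(-\Psi''+p\Psi'+4\Psi/w)$ and $M_+(q\Psi)=-q(\Psi'-p\Psi)'$, so
$$
M_+M_-(q\Psi)=q\big(\Psi''-2p\Psi'+(4-8/w)\Psi\big)''.
$$
For $\Psi=\varphi''$ the bracket equals $\lambda^2\varphi$, by (4). For $\lambda\ne0$, Eq. (4) also shows that $Z=0$ forces $f=0$.

We have $M_-\ge1$, and $M_+\geq0$ because $M_+w^{1/2}=0$. Pairing (5) with $M_-Z$ shows that $\mathcal H$ has no nonreal eigenvalue. Its essential spectrum is real, so *$\mathcal H-\lambda$ is invertible on $L^2$ for nonreal $\lambda$.*

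From now on $\operatorname{Re}\lambda>0$ and $\operatorname{Im}\lambda>0$. Put
$$
n=\sqrt{1-\lambda},\qquad m=\sqrt{1+\lambda},\qquad \vartheta=\arg\lambda^2\in(0,\pi).
$$
Then $\operatorname{Re}m>\operatorname{Re}n>0$ and $0<\operatorname{Im}m<-\operatorname{Im}n$. The four exponents $s=\pm n,\pm m$ thus have distinct imaginary parts. Each gives a solution $J_s^\pm$ equal, near $\pm\infty$, to $e^{sy}$ times a power series in $e^{\mp2y}$. Its leading vector is $(1,0)$ for $s=\pm n$ and $(0,1)$ for $s=\pm m$. Since $\lambda$ is not an eigenvalue, there is a unique *scattering solution*
$$
f=J_n^++R\,J_{-n}^++R'J_{-m}^+=T\,J_n^-+T'J_m^- . \tag{6}
$$

**Proposition 1.** *For all $b\in(0,1)$ and all $\lambda$ in the open first quadrant, $T\ne0$ and $R\neq0$.*

### B. Counting Sign Changes

Let $\angle(z,z')\in[0,\pi]$ denote the angle between two nonzero complex numbers. A *chain* on an interval consists of analytic functions $\varphi_0,\dots,\varphi_4$, not identically zero, with
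$$
\varphi_j'=c_j\varphi_{j+1},\quad c_j>0\quad(0\le j\le3),\qquad \varphi_4=\lambda^2\varphi_0 .
$$
Away from their zeros, set $V=\sum_{j=0}^3\angle(\varphi_j,\varphi_{j+1})$. The next lemma is an averaged form of the classical Budan–Fourier argument [17].

**Lemma 1.** *$V$ is nonincreasing. If $\varphi_j(y_0)=0$, then $\angle(\varphi_j,\varphi_{j+1})$ tends to $0$ as $y\downarrow y_0$ and to $\pi$ as $y\uparrow y_0$.*

*Proof.* Fix $y_1<y_2$ at which no $\varphi_j$ vanishes. Let $z_j(\alpha)$ count the zeros of $r_j=\operatorname{Re}(e^{i\alpha}\varphi_j)$ in $[y_1,y_2]$. By analyticity, $z_j$ is essentially bounded. Let $\sigma_j(y)$ be $1$ if $r_jr_{j+1}<0$ at $y$, and $0$ otherwise. For almost every $\alpha$, Rolle's theorem gives
$$
z_j\le z_{j+1}+\sigma_j(y_1)-\sigma_j(y_2).
$$
Sum over $j$ and integrate over $\alpha\in(0,\pi)$. The counts cancel because $z_4(\alpha)=z_0(\alpha+\vartheta)$, and $\int\sigma_j\,d\alpha=\angle(\varphi_j,\varphi_{j+1})$. This gives $V(y_2)\le V(y_1)$.

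At a zero of order $r$ we have $\varphi_j'/\varphi_j\sim r/(y-y_0)$, which gives the second claim. ∎

### C. Proof That $T\ne0$

The equations $M_\pm\chi_\pm=0$ have positive even solutions growing like $e^{|y|}$. By (5),
$$
\varphi_0=Z/\chi_-,\qquad \varphi_1=\chi_-^2\varphi_0',\qquad \varphi_2=-M_-Z/\chi_+,\qquad \varphi_3=\chi_+^2\varphi_2'
$$
is a chain on $\mathbb R$, with $c_1=c_3=\chi_+\chi_-$. If $Z\sim ce^{sy}$ at one end, then $V$ tends there to $2|\arg(s-1)|+2|\arg(s+1)|$. Since $m^2-1=\lambda$ and $n^2-1=-\lambda$, this limit is $\vartheta$ for $s=m$ and $2\pi-\vartheta$ for $s=n$.

If $T=0$, then $V(-\infty)=\vartheta<2\pi-\vartheta=V(+\infty)$, contradicting Lemma 1. ∎

### D. Proof That $R\neq0$

The zeros of $w$ are simple and lie at $\pm y_*+i\pi/2+i\pi\mathbb Z$, where $\cosh2y_*=1/a$. At each of them the Frobenius exponents of (4) are $0,1,2,5$. With $\tau$ the local coordinate, every solution is analytic up to a multiple of $e(\tau)\log\tau$, where $e\sim\tau^5$ is an analytic solution. Thus $\varphi,\varphi',\varphi''$ have limits at the zero, and $\varphi'''$ is bounded. If the three limits vanish, then $\varphi$ is a multiple of $e$.

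The function $\varphi$ belonging to $J_s^\pm$ is $e^{(s\pm1)y}$ times a power series in $e^{\mp2y}$, convergent for $\pm\operatorname{Re}y>y_*$. Let $h(y)$, for $y>y_*$, be the value at $y+i\pi/2$ of the one belonging to $J_{-m}^+$. On the lines $\operatorname{Im}y=\pm\pi/2$, Eq. (4) holds with $w$ replaced by $\hat w=1-a\cosh2y$.

*Step 1: reduction to the singular line.* Suppose $R=0$. Continue the function $\varphi$ of (6) to the strip $|\operatorname{Im}y|\le\pi/2$, and set
$$
g(y)=\varphi(y+i\pi/2)-e^{i\pi(n+1)}\varphi(y-i\pi/2),\qquad y\in\mathbb R .
$$
This function is $C^2$ and solves (4), with $\hat w$, away from $\pm y_*$. The contributions of $J_n^\pm$ cancel in it. So $g$ is a multiple of $h(y)$ for $y>y_*$, and a multiple of $h(-y)$ for $y<-y_*$.

If $g\equiv0$, then $e^{-(n+1)y}\varphi$ extends to an $i\pi$-periodic function. It is entire, because it is bounded near the zeros of $w$. Its growth at both ends forces $\varphi=\alpha e^{(n+1)y}+\beta e^{(n-1)y}$ with $\alpha\neq0$. Substituting into (4) gives
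$$
(n+1)^2\alpha=a(n-1)^2\beta,\qquad a(n+1)^2\alpha=(n-1)^2\beta .
$$
Hence $a=1$, which is the excluded cubic case. So $g\not\equiv0$. Passing to its even or odd part, we may assume that $g$ is even or odd.

*Step 2: the outer interval.* We claim that $h,h',h''$ are nonzero at $y_*$, and that there
$$
\angle(h,h')+\angle(h',h'')>2\pi-\vartheta. \tag{7}
$$
With $p=-\hat w'>0$, Eq. (3) shows that
$$
\varphi_0=h,\qquad \varphi_1=h',\qquad \varphi_2=h''/p,\qquad \varphi_3=p^2\varphi_2'/\hat w^2
$$
is a chain on $(y_*,\infty)$, with $c_3=p/\hat w^2$. Put $\theta_j=\arg(-\varphi_{j+1}/\varphi_j)$, so that $\sum|\theta_j|=4\pi-V$.

Since $h\sim ce^{(1-m)y}$, as $y\to\infty$ the angles $\theta_0,\theta_1$ tend to $\arg(m-1)$, and $\theta_2,\theta_3$ tend to $\arg(m+1)$. Thus $\sum|\theta_j|\to\vartheta$, and Lemma 1 gives $\sum|\theta_j|\le\vartheta$ everywhere. As $\sum\theta_j\equiv\vartheta\pmod{2\pi}$, it follows that
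$$
\theta_j\ge0,\qquad \textstyle\sum_j\theta_j=\vartheta<\pi .
$$
A zero of $\varphi_j$ would force $|\theta_j|\to\pi$, so there is none. By the local form of $h$, the same argument applies to $\varphi_0,\varphi_1,\varphi_2$ at the endpoint $y_*$.

Let $\theta=\theta_2+\theta_3$. Since $(\arg\varphi_j)'=-|\varphi_j'/\varphi_j|\sin\theta_j$, we get
$$
\theta'=-|\varphi_0'/\varphi_0|\sin\theta_0+|\varphi_2'/\varphi_2|\sin\theta_2\le|\varphi_2'/\varphi_2|\,\theta .
$$
The last coefficient is bounded near $y_*$. If $\theta(y_*)=0$, Gronwall's inequality gives $\theta\equiv0$, although $\theta(\infty)>0$. Hence $\theta_0+\theta_1<\vartheta$ at $y_*$, which is (7).

*Step 3: the inner interval.* By Step 2, $g$ cannot vanish identically on $(-y_*,y_*)$, for then it would vanish everywhere. On this interval $\hat w>0>\hat w''$, and (4) reads
$$
(g'''/\hat w^2)'-\rho\,g''=\lambda^2g/\hat w^2,\qquad \rho=(4\hat w-2\hat w'')/\hat w^3>0 .
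$$
The even solution of $(\chi'/\hat w^2)'=\rho\chi$ with $\chi(0)=1$ is therefore positive. So
$$
\varphi_0=g,\qquad\varphi_1=g',\qquad\varphi_2=g''/\chi,\qquad\varphi_3=\chi^2\varphi_2'/\hat w^2
$$
is a chain, with $c_3=\chi/\hat w^2$.

By parity, either $\varphi_0,\varphi_2$ or $\varphi_1,\varphi_3$ vanish at $0$. In both cases Lemma 1 gives, as $y\downarrow0$,
$$
V=\angle(\varphi_0,\varphi_2)+\angle(\varphi_2,\lambda^2\varphi_0)+o(1)\le2\pi-\vartheta+o(1).
$$
Here we used that the pairwise angles of three directions sum to at most $2\pi$.

On the other hand, $V\ge\angle(g,g')+\angle(g',g'')$. If $g$ is a nonzero multiple of $h$ beyond $y_*$, the limit of this sum as $y\uparrow y_*$ exceeds $2\pi-\vartheta$, by (7). Otherwise $g$ is a multiple of $e$ just below $y_*$, and the limit is $2\pi$. Either case contradicts Lemma 1. ∎

### E. One Resonant Frequency

The following estimate is needed for a single ratio of the collision parameters.

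**Lemma 2.** *Let $b<1/4$, $\omega=\sqrt{3/5}$ and $\lambda=4\omega^2+4i\omega$. In the basis $J_s^+$, the solution $J_m^-$ has a nonzero coefficient on $J_{-n}^+$.*

*Proof.* Here $n=1-2i\omega$ and $m=2+i\omega$. Put $\mathcal W=b/w^2$ and $g_{1,2}=(\lambda^{-1}M_-Z\pm Z)/2$. By (5),
$$
g_1''-n^2g_1=\mathcal W(g_1-2g_2),\qquad g_2''-m^2g_2=\mathcal W(g_2-2g_1).
$$
Up to a constant factor, $J_m^-$ corresponds to $g_j=e^{my}G_j$, where
$$
G_1=K_n*\big[\mathcal W(G_1-2G_2)\big],\qquad G_2=1+K_m*\big[\mathcal W(G_2-2G_1)\big].
$$
The kernels are $K_s(\tau)=e^{-m\tau}\sinh(s\tau)/s$ for $\tau>0$, and zero otherwise. They satisfy $|K_m|\le\frac14$ and $|K_n|\le e^{-2\tau}\sinh\tau<\frac14$.

Write $\mathcal W=(b/4a^2)\,r(y)\operatorname{sech}^4y$. Then $\frac67<4a^2/(1+a)^2\le r\le1$, and $\int\mathcal W\le\frac19$. The quantity $A=\sup(|G_1|+|G_2-1|)$ therefore obeys $A\le(1+A)/12$, so $A\le\frac1{11}$.

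By variation of constants, the coefficient of $e^{-ny}$ in $g_1$ at $+\infty$ is a nonzero multiple of
$$
I=\int e^{(3-i\omega)y}\operatorname{sech}^4y\;r\,(G_2-G_1/2)\,dy .
$$
Here $|r(G_2-G_1/2)-1|\le\frac17+\frac1{11}<\frac14$. We use
$$
B(z)=\int e^{zy}\operatorname{sech}^4y\,dy=\frac{\pi z(4-z^2)}{6\sin(\pi z/2)},
$$
which gives $|B(3-i\omega)|\ge B(3)/\cosh(\pi\omega/2)>B(3)/2$. Hence $|I|>B(3)/4>0$. Only $J_{-n}^+$ can contribute this exponent. ∎

## IV. Expansion of the Incoming State

We return to the variables of (1). By reflection and translation we assume $\kappa_1\le\kappa_2$ and $x_1=x_2=0$. Put
$$
y_1=x-2v_1t,\qquad y_2=2v_2t-x,\qquad d=y_1+y_2=-2vt,\qquad j'=3-j .
$$
*Line $j$* is the line $y_j=0$. For $t<0$, the gap between the solitons is the region $y_1,y_2>0$.

### A. Frequencies

A *monomial* is a polynomial in $(t,x)$ times $e^{\ell}$, where $\ell$ is a complex linear form. Its *frequency* $\mu_j$ on line $j$ is defined by $e^{\ell-i\Theta_j}=\text{const}\cdot e^{-i\mu_jt+s_jy_j}$. The *order* of a frequency is $o(\mu)=\operatorname{Im}\mu/2v$. With $o_j=o(\mu_j)$,
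$$
|e^\ell|=e^{-o_1y_2-o_2y_1},\qquad \operatorname{Re}s_j=o_j-o_{j'} .
$$
In the products forming $N$, frequencies add, and conjugation replaces $\mu$ by $\mu^*=-\bar\mu$.

A solution $e^\ell$ of $\mathcal Le^\ell=0$ that decays as $y_j\to+\infty$ is a *wave emitted by line $j$*. If it has frequency $\mu$ there, then $s_j=ik_j(\mu)$, where $k_j(\mu)=\sqrt{\mu-\kappa_j^2}$ and $\operatorname{Im}k_j>0$. It arrives at the other line with frequency
$$
\Phi_j(\mu)=\kappa_{j'}^2+(k_j(\mu)+v)^2,\qquad o(\Phi_j(\mu))=o(\mu)+\operatorname{Im}k_j(\mu). \tag{8}
$$
Let $\Lambda_1,\Lambda_2$ be the smallest sets that contain $0$, are closed under addition and under $*$, and satisfy $\Phi_j(\Lambda_j)\subset\Lambda_{j'}$. Their nonzero elements have order at least $\kappa_1$.

*Only finitely many elements have order below a given bound.* Indeed, the order of an element is the sum of $\operatorname{Im}k$ over all applications of $\Phi$ used to build it. The quantity $|\mu|^{1/2}$ is subadditive, and $\Phi$ increases it by at most a constant. So $|k|\le Cr$ at the $r$-th application. There, either $\mu=0$ and $\operatorname{Im}k=\kappa_j$, or $\operatorname{Im}k=\operatorname{Im}\mu/(2\operatorname{Re}k)\ge c/r$. Since $\sum1/r$ diverges, the number of applications is bounded.

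### B. Matched Expansions

Call a smooth function of $y$ *regular* if at each end it has a differentiable asymptotic expansion in terms $y^re^{sy}$, with finitely many terms above any exponential order. If $(\mathcal H-\lambda)f$ is regular, then so is $f$. This follows by repeatedly moving the decaying potential to the right side and solving the constant-coefficient equation.

**Proposition 2.** *There are formal series $\mathcal U_j=\sum_{\lambda\in\Lambda_j}e^{-i\lambda t}F_{j,\lambda}(t,y_j)$, with $F_{j,0}=Q_{\kappa_j}$ and each $F_{j,\lambda}$ a polynomial in $t$ with regular coefficients, such that:*

1. *$\mathcal U_j$ solves (2) frequency by frequency, and each $F_{j,\lambda}$ decays exponentially as $y_j\to-\infty$.*
2. *Expansion at $y_j\to+\infty$ turns $e^{i\Theta_1}\mathcal U_1$ and $e^{i\Theta_2}\mathcal U_2$ into the same series of monomials, the gap series. Its frequencies lie in $\Lambda_1\times\Lambda_2$.*
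3. *For each $\sigma>0$, the terms of $e^{i\Theta_j}\mathcal U_j$ with $\operatorname{Im}\lambda<\sigma$ approximate $u$ in $H^1(y_j<0)$ up to $O(|t|^Ce^{\sigma t})$, as $t\to-\infty$.*

*Proof.* We use induction on the order. At order zero, the monomials of $S_j$ have frequencies $0$ and $(r+1)\Phi_j(0)+r\Phi_j(0)^*$, $r\geq0$.

Suppose that the terms of order less than $K$ are constructed and agree on the monomials with $o_1,o_2<K$. They define the gap series for $\min(o_1,o_2)<K$. The equation for the coefficient of a monomial involves only monomials with no larger $o_1$ and $o_2$, so (1) holds for these coefficients. When $o_1=o_2=K$, the exponent $s_j$ is imaginary while $\mu_j$ is not real. Then $\mathcal L$ is invertible on such monomials, and (1) determines their coefficients.

Let $G$ be the finite sum of the gap monomials with $o_j=K$ and $o_{j'}\le K$, written in frame $j$. We seek the order-$K$ part of $\mathcal U_j$ as $G$, smoothly cut off to $y_j>0$, plus a correction. For each pair $\lambda,\lambda^*$, the correction solves
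$$
(\lambda+i\partial_t-\mathcal H)f=\text{source}.
$$
The source is polynomial in $t$ and regular. It decays at $-\infty$ by item 1, and at $+\infty$ because the gap equations hold for $o_{j'}\le K$. Since $\mathcal H-\lambda$ is invertible, a finite Neumann series in $\partial_t$ gives a unique decaying regular solution. If $\lambda=\lambda^*$, uniqueness makes its two components conjugate.

The new monomials have $o_{j'}>K$. Suppose one of them had $\mu_{j'}\notin\Lambda_{j'}$, and take one with least $o_{j'}$. The nonlinearity cannot contribute to it, so its exponential is a wave emitted by line $j$. Then $\mu_{j'}=\Phi_j(\lambda)\in\Lambda_{j'}$, a contradiction. This proves items 1 and 2.

For item 3, truncate both series after order $K$ and glue them with a cutoff varying on $d/3\le y_1\le2d/3$. Call the result $u_K$. On $0\le y_j\le2d/3$, a term of order $o$ is $O(d^Ce^{-od/3})$. The same bound holds in the overlap for a monomial having either order equal to $o$. So $u_K$ solves (1) up to $O(e^{-Kd/3})$ in $H^1$, and $u_K-S_1-S_2$ decays exponentially.

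For large $|t|$, the map $N$ is Lipschitz in $H^1$ near $u_K$, with a constant independent of $K$. For large $K$, Duhamel's formula from $-\infty$ is therefore a contraction, as in [18]. It gives a solution $u_K+O(e^{-Kd/3})$, which equals $u$ by uniqueness. Since $K$ is arbitrarily large, item 3 follows. ∎

## V. Tail Analysis: Origin of Inelasticity

Expansion of $e^{i\Theta_j}\mathcal U_j$ at $y_j\to-\infty$ gives the *left tail* ($j=1$) and the *right tail* ($j=2$). The exponential in a left-tail monomial has modulus $e^{\eta(x-2\xi t)}$, with $\eta>0$ and
$$
\xi=v_1-\operatorname{Im}\lambda/2\eta .
$$
We call $\xi$ its velocity. On the right, $\xi=v_2+\operatorname{Im}\lambda/2\eta$. The velocity of a product is a weighted mean of the velocities of its factors.

**Proposition 3.** *Suppose $u$ is pure at $+\infty$. Then every monomial with $\lambda\ne0$ satisfies $\xi\ge\min v'_l$ in the left tail, and $\xi\le\max v'_l$ in the right tail.*

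*Proof.* By symmetry we treat the left tail. Suppose the claim fails. Among the offending monomials take those with least $\operatorname{Im}\lambda=\sigma$, and among these one with least $\xi$. After a Galilean boost, this velocity is $0$. Then $v_1>0$, all $v'_l>0$, and the decay rate of the monomial is $\eta_*=\sigma/2v_1$.

Monomials with $\operatorname{Im}\lambda<\sigma$ now have $\xi>0$, and those with $\operatorname{Im}\lambda=\sigma$ have $\xi\geq0$. Let $W$ be the sum of those with $\operatorname{Im}\lambda=\sigma$ and $\xi=0$. The nonlinearity does not contribute to $W$, so $\mathcal LW=0$. Hence
$$
W=P(t,x)e^{\eta_*x+i\eta_*^2t},
$$
where $P$ is a polynomial and $P(0,\cdot)\ne0$.

*Step 0: weighted classes.* Write $y=y_1$ and $\Omega=\{(t,x):x\le0,\ y\le0\}$, for all real $t$. On $\Omega$ we have $|t|\lesssim|x|+|y|$. Below, $\delta>0$ is small and spatial norms are taken over sections of $\Omega$. Let $\mathcal D_\eta$ be the class of functions $F$ for which $\|e^{-\eta x}F(t)\|_{L^2}$ decays exponentially as $|t|\to\infty$.

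Let $U$ be the sum of the terms of $e^{i\Theta_1}\mathcal U_1$ with $\operatorname{Im}\lambda<\sigma$, regarded as a function on all of $\Omega$. Because $\xi>0$, a term with $\operatorname{Im}\lambda=2v_1\beta$ is $O((1+|t|)^Ce^{\beta x+\delta y})$, together with its derivatives. Thus $|U|\lesssim e^{\delta y}$. The residual $\mathcal LU+N(U)$ consists of products with total $\beta\ge\eta_*$, so it lies in $\mathcal D_\eta$ for all $\eta<\eta_*$.

Put $z=u-U$. It decays exponentially in $H^1$ as $t\to+\infty$, because all outgoing solitons leave $\Omega$. By Proposition 2,
$$
\|z(t)\|_{H^1}\lesssim e^{2v_1\eta't}\qquad(t<0) \tag{9}
$$
for every $\eta'<\eta_*$.

Let $\zeta$ be a smooth function of $\max(x,y)$, equal to $1$ below $-1$ and to $0$ above $0$. Then $F=\mathcal L(\zeta z)$ satisfies
$$
|F|\lesssim F_0+e^{\delta y}|z|+|z|^3 . \tag{10}
$$
Here $F_0$ collects the residual and the cutoff terms. Both $F_0$ and $(1-\zeta)z$ lie in $\mathcal D_\eta$ for all $\eta<\eta_*$.

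If $z\in\mathcal D_\eta$ and (9) holds with some $\eta'>\eta$, then
$$
e^{\delta y}z\in\mathcal D_{\eta+\epsilon(\eta'-\eta)},\qquad |z|^3\in\mathcal D_{2\eta},\qquad \epsilon=\min(\tfrac12,\delta/\eta'). \tag{11}
$$
The first inclusion is Hölder's inequality, since $x-y=2v_1t$. The second follows from $|z(x)|^2\le2\|z\|_{L^2(-\infty,x)}\|z_x\|_{L^2}$.

Since $\zeta z\to0$ at both ends,
$$
\zeta z(t)=-i\int_{-\infty}^te^{i(t-s)\partial^2}F(s)\,ds=i\int_t^\infty e^{i(t-s)\partial^2}F(s)\,ds. \tag{12}
$$
We shall use the first formula for positive wave numbers and the second for negative ones, a device from [19].

*Step 1: some exponential decay.* Let $A(X)=\sup_t\|\zeta z(t)\|_{L^2(x<-X)}$, which tends to $0$ as $X\to\infty$. By (10), and by (11) with $\eta=0$,
$$
\int\|F(s)\|_{L^2(x<-X)}\,ds\lesssim A(X)^2+e^{-cX}.
$$
Apply the Fourier multiplier $\Pi(p)=\sqrt{X/\pi}\int_0^\infty e^{-X(p-p')^2}dp'$ to the first formula in (12), and $1-\Pi(p)=\Pi(-p)$ to the second. For $0\le\tau\le X$ and real $p$,
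$$
|\Pi(p-i\eta)e^{-i\tau(p-i\eta)^2}|\le e^{X\eta^2}\,\Pi(p)\,e^{-2\tau\eta p}\le e^{2X\eta^2}.
$$
Conjugate by $e^{-\eta x}$ with $\eta=\frac14$. This shows that $\Pi e^{i\tau\partial^2}$ maps $L^2(x>-X)$ to $L^2(x<-2X)$ with norm at most $e^{-X/8}$. The same holds for $(1-\Pi)e^{-i\tau\partial^2}$. Times with $|t|>X/2$ or $|s|>X/2$ contribute $O(e^{-cX})$. Therefore
$$
A(2X)\le CA(X)^2+Ce^{-cX}.
$$
For large $C'$, the function $\tilde A(X)=CA(X)+C'e^{-cX/2}$ satisfies $\tilde A(2X)\le\tilde A(X)^2$. So $A$ decays exponentially, and by interpolation $z\in\mathcal D_\eta$ for some $\eta>0$.

*Step 2: decay up to $\eta_*$.* Suppose $F\in\mathcal D_\eta$. Take the Fourier transform of (12) at $p=p_1-ip_2$, with $0\le p_2<\eta$. Since $|e^{-ip^2\tau}|=e^{-2p_1p_2\tau}$, the first integral converges for $p_1>-c$ and the second for $p_1<c$. They are holomorphic and agree on the real axis, so they define one function in the strip.

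Use the first integral for $p_1\geq0$ and the second for $p_1\le0$. This bounds the $L^2$ norm on each horizontal line, uniformly in $t$. The Paley–Wiener theorem and interpolation give $z\in\mathcal D_{p_2}$ for all $p_2<\eta$.

By (10) and (11), any admissible exponent below $\eta_*$ can thus be increased, by an amount that stays positive as long as it stays away from $0$ and $\eta_*$. Hence $z\in\mathcal D_\eta$ for all $\eta<\eta_*$.

*Step 3: the pole.* For $\eta<\eta_*$, integration by parts gives
$$
\int e^{-\eta x}\zeta z(0,x)\,dx=i\iint_{t>0}e^{-\eta x-i\eta^2t}F\,dx\,dt .
$$
For $t>0$ we have $y\le x$, so the factors $e^{\delta y}$ supply extra decay in $x$, and the cutoff terms are supported in $|x|\le1$. By (10) and (11), $F$ therefore lies in $\mathcal D_\eta$ on $t>0$ for some $\eta>\eta_*$. So the left side stays bounded as $\eta\uparrow\eta_*$.

Now add to $U$ the terms with $\operatorname{Im}\lambda=\sigma$. Call the result $U^\sharp$, put $z^\sharp=u-U^\sharp$, and consider only $t<0$. There $|t|,|y|\lesssim|x|$ and $x\le y$. So $|U^\sharp|\lesssim e^{\delta y}$, and $z^\sharp\in\mathcal D_\eta$ for all $\eta<\eta_*$.

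The residual of $U^\sharp$ consists of products with total $\beta>\eta_*$, and (9) holds for $z^\sharp$ with some $\eta'>\eta_*$. By (10) and (11), $\mathcal L(\zeta z^\sharp)$ lies in $\mathcal D_\eta$ on $t<0$ for some $\eta>\eta_*$. Integrating over $t<0$ as above shows that $\int e^{-\eta x}\zeta z^\sharp(0,x)\,dx$ also stays bounded as $\eta\uparrow\eta_*$.

But
$$
(z-z^\sharp)(0,x)=P(0,x)e^{\eta_*x}+O(e^{(\eta_*+\delta)x}),
$$
and the corresponding integral has a pole at $\eta_*$. This is a contradiction. ∎

## VI. Absence of Elastic Scattering

### A. The Bouncing Tail

The leading tail of soliton 1 is a wave that arrives at line 2. Its successive reflections have frequencies
$$
\lambda_r=\kappa_j^2+(rv+i\kappa_1)^2,\qquad o(\lambda_r)=r\kappa_1,\qquad\operatorname{Re}\lambda_r>0,
$$
where $j=2$ for odd $r$ and $j=1$ for even $r$. Call step $r$ *clean* if

- (a) $\lambda_r$ is not a sum of two nonzero elements of $\Lambda_j$, and
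- (b) $\lambda_r^*\notin\Phi_{j'}(\Lambda_{j'})$.

**Lemma 3.** *Suppose the $r$-th wave occurs in the gap series with a nonzero constant coefficient, and step $r$ is clean. Then the $(r+1)$-th wave also occurs with a nonzero constant coefficient. Moreover, the left tail contains the velocity $v_1-rv$ if $r$ is even, and the right tail contains $v_2+rv$ if $r$ is odd.*

*Proof.* By (a), $f=(F_{j,\lambda_r},\overline{F_{j,\lambda_r^*}})$ solves $(\lambda_r+i\partial_t-\mathcal H)f=0$, and it decays at $-\infty$. Its leading coefficient in $t$ solves $\mathcal Hf=\lambda_rf$.

A component along $J_m^+$ would be a wave emitted by line $j'$ and arriving with frequency $\lambda_r^*$. This is excluded by (b) and Proposition 2. The component along $J_n^+$ is the $r$-th wave, whose coefficient is constant. If $f$ depended on $t$, its leading coefficient would thus be an eigenfunction.

So $f$ is a nonzero multiple of (6). Proposition 1 gives a nonzero reflected wave and a nonzero transmitted wave. The latter has $\eta=\kappa_1$, and hence the stated velocity. ∎

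If (b) fails, say $\lambda_r^*=\Phi_{j'}(\mu)$, then (8) gives
$$
o(\mu)=r\kappa_1-\operatorname{Re}\sqrt{\kappa_j^2+\lambda_r}<(r-1)\kappa_1 . \tag{13}
$$
The inequality is $\operatorname{Re}m>\operatorname{Re}n$, in unscaled form.

### B. Proof of Theorem 1

Step 1 is clean, by (13) and because $\kappa_1$ is the least nonzero order.

At step 2, condition (a) holds. Indeed, $\Lambda_1$ has elements of order $\kappa_1$ only if $\kappa_1=\kappa_2$. Their real parts are then $\pm v^2$, whereas $\operatorname{Re}\lambda_2=4v^2$. By (13), condition (b) can fail only if $\mu=0$, that is, if
$$
\kappa_2=2\kappa_1,\qquad 5v^2=3\kappa_1^2 . \tag{14}
$$
Outside this case, Lemma 3 puts the velocity $v_2-v$ in the left tail.

Now assume (14). The profile $f$ at frequency $\lambda_2$ still solves the homogeneous equation. Both arriving waves have constant coefficients, so $f$ is independent of $t$, and $f=c_1J_n^-+c_2J_m^-\neq0$. If $c_1\ne0$, the left tail again contains $v_2-v$. If $c_1=0$, Lemma 2 applies, because soliton 1 has $b=\frac14\cdot\frac{16}{3}\kappa_2^2<\frac14$. It shows that the third wave is present.

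Step 3 is then clean:

- Condition (b) follows from the equality in (13). We have $\operatorname{Re}(\kappa_2^2+\lambda_3)=\frac{62}5\kappa_1^2>9\kappa_1^2$, so $o(\mu)$ would be negative.
- For (a), note that $\Phi_2(0)$, $\Phi_2(\lambda_1)$ and $\Phi_2(\lambda_1^*)$ have order at least $2\kappa_1$. By induction on the order, so does every nonzero element of $\Lambda_1$. Hence every element of $\Lambda_2$ of order at most $2\kappa_1$ is a sum of copies of $\lambda_1$ and $\lambda_1^*$. If (a) failed, $\operatorname{Re}\lambda_3=14v^2$ would be an integer multiple of $\operatorname{Re}\lambda_1=6v^2$.

So in this last case the right tail contains $v_1+2v$.

Suppose $u$ is pure at $+\infty$. In all cases Proposition 3 gives
$$
\min v'_l\le v_2-v\qquad\text{or}\qquad\max v'_l\ge v_1+2v .
$$
The conserved ratio of momentum to mass lies in $(v_2,v_1)$ and also in $[\min v'_l,\max v'_l]$. Hence $\max v'_l-\min v'_l>v$, and in particular $\nu\ne1$. If $\nu=2$, the same argument applied to $\bar u(-t,x)$ gives the opposite strict inequality. So $\nu\ge3$. ∎

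### C. Proof of Theorem 2

We claim that every $\lambda\in\Lambda_j$ satisfies
$$
|\operatorname{Re}\lambda|\le B_j(\lambda):=\kappa_j^2-\kappa_1^2+(\operatorname{Im}\lambda/2\kappa_1)^2 . \tag{15}
$$
This holds at $0$ and is preserved by $*$. A sum of two nonzero elements satisfies it strictly, because
$$
B_j(\lambda+\mu)-B_j(\lambda)-B_j(\mu)\ge2v^2-(\kappa_2^2-\kappa_1^2)>0 .
$$
Write $k_j(\lambda)=\xi+i\eta$, with $\xi\ge0$. Then $\operatorname{Re}\lambda\le B_j$ is equivalent to $\eta\ge\kappa_1$, and $-\operatorname{Re}\lambda\le B_j$ is equivalent to
$$
(\eta^2+\kappa_1^2)(1-\xi^2/\kappa_1^2)\le2\kappa_j^2 .
$$
The map $\Phi_j$ keeps $\eta$ and replaces $\xi$ by $\xi+v$. It lowers the left side by at least $2v^2$ and changes the right side by less than $2v^2$. This proves (15), with $-\operatorname{Re}\lambda<B_j(\lambda)$ on the image of $\Phi_{j'}$.

Since $\operatorname{Re}\lambda_r=B_j(\lambda_r)$, every step is clean. By Lemma 3, the tails contain arbitrarily large velocities. Proposition 3 then shows that $u$ is not pure at $+\infty$. ∎

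## VII. Conclusions and Outlook

We have obtained three results.

1. Two flat-top solitons never emerge from a collision as a pure two-soliton, for any widths, speed or relative phase.
2. For equal solitons, and more generally when $|\kappa_1^2-\kappa_2^2|<v^2$, they do not emerge as a pure multi-soliton of any size.
3. The obstruction is the nonzero reflection of one soliton's tail by the other. The reflection coefficient does not depend on the relative phase, so the phase cannot remove it.

The antiphase collisions of [11] can therefore be nearly elastic but not completely elastic. The absence of width exchange in them is explained by symmetry: by uniqueness, the antiphase solution of two equal solitons is odd in the center-of-mass frame. The very small radiation energy recorded in [11], about $6\times10^{-10}$, is consistent with the smallness proved in [7] for slow collisions.

Our results have three limits. They give no lower bound on the radiated energy. They concern solitons arriving from infinite separation, with purity understood in the rapidly convergent class where [14] gives existence and uniqueness; slower convergence to a sum of solitons is not excluded. Finally, when $|\kappa_1^2-\kappa_2^2|\ge v^2$, we have not ruled out a pure outgoing state of three or more solitons. It would also be of interest to extend Proposition 1 to the thin-top case $g_3>0$, where the singularities move to the imaginary axis.
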